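\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\AV}{AV}
\DeclareMathOperator{\GK}{GKdim}

\title[Weight modules and chambers of the null cone]{Weight modules for $\W$-algebras\\ and chambers of the null cone}
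\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Fernando--Mathieu classification of simple weight modules with finite-dimensional weight spaces to all finite $\W$-algebras and all affine $\W$-algebras at noncritical level. More generally, we treat almost commutative algebras and strongly finitely generated conformal vertex algebras. Every simple module is induced from a cuspidal one along a facet of a hyperplane arrangement; for a vertex algebra, it is therefore a spectral flow of a positive energy twisted module. Cuspidal modules come from rank one local systems on a torus and are parametrized by complements of toric arrangements. For quasi-lisse vertex algebras we deduce that there are finitely many coherent families up to spectral flow, and that finitely generated modules with finite-dimensional weight spaces have finite length. The proofs rest on the decomposition of the null cone into chambers.
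\end{abstract}

\maketitle

\section{Introduction}

The simple weight modules with finite-dimensional weight spaces over a semisimple Lie algebra $\g$ were classified by Fernando \cite{Fe} and Mathieu \cite{Ma}. Each is parabolically induced from a cuspidal module, cuspidal modules come in coherent families, and each family is determined by a highest weight module. The same picture, enlarged by spectral flow, underlies the standard module formalism of logarithmic conformal field theory \cite{CR}. For $\W$-algebras it has, to our knowledge, been established only in special cases. The purpose of this paper is to establish it in general.

The classical arguments begin with the fact that root vectors are locally ad-nilpotent, which has no evident counterpart for the generators of a $\W$-algebra. We start instead from the point of view of Boixeda Alvarez and Morton-Ferguson \cite{BM}. They observe that having finite-dimensional weight spaces is a condition on singular support: the associated variety must lie in the null cone of the torus. This null cone is a union of pieces indexed by Weyl chambers, and they assemble their category of weight modules from one copy of Category $\mathcal O$ for each chamber.

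In \cite{BM} the theorems of Fernando and Mathieu are an input. We will see that the singular support condition is strong enough to prove them, and that in this form the argument needs no Lie algebra. The ad-nilpotent elements are then supplied by the components of the associated variety.

\subsection{Two classes of algebras}

We work over $\C$. Fix a lattice $X$, and put $\ft=\Hom(X,\C)$ and $T=\Hom(X,\C^\times)$.

\begin{definition}
A \emph{filtered algebra} will mean an $X$-graded algebra $A$ with the following two structures.
\begin{enumerate}
\item A linear map $\ft\to A_0$ such that $[h,a]=\chi(h)a$ for $h\in\ft$ and $a\in A_\chi$.
\item An exhaustive algebra filtration $\C\cdot1=F_0A\subset F_1A\subset\cdots$ by graded subspaces, with $\gr A$ commutative and finitely generated.
\end{enumerate}
A \emph{vertex algebra} will mean an $X$-graded conformal vertex algebra $V$ that is strongly generated by finitely many vectors of positive rational conformal weight. It comes with a linear map from $\ft$ to the primary vectors of conformal weight $1$ and weight $0\in X$, such that $h_{(0)}$ acts in weight $\chi$ by $\chi(h)$.
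\end{definition}

The first class contains the finite $\W$-algebras \cite{Pr} and the filtered quantizations of conical symplectic singularities. The second contains the affine $\W$-algebras $\W^k(\g,e)$ at noncritical level \cite{KW} and all of their quotients. Modules over vertex algebras are weak modules.

\begin{definition}
A \emph{finite weight module} is a finitely generated module which is a direct sum of finite-dimensional generalized eigenspaces for $\ft$, or for $\ft\oplus\C L_0$ in the vertex algebra case.

Let $N$ be a simple finite weight module over a filtered algebra, and let $X_N\subset X$ be generated by the differences of its weights. The \emph{rank} of $N$ is the rank of $X_N$. We call $N$ \emph{cuspidal} if its weights come within a bounded distance of every point of their coset of $X_N$.
\end{definition}

To each $\gamma\in\ft_\Q$ we will attach a filtered algebra $A_\gamma$. It is a Cartan subquotient in the first case and a twisted Zhu algebra in the second, and it depends only on the facet of $\gamma$ in a hyperplane arrangement. A simple finite weight module $N$ over $A_\gamma$ induces a simple module $L_\gamma(N)$ over the original algebra. When $N$ is finite-dimensional we call $L_\gamma(N)$ a \emph{highest weight module}.

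\begin{theorem}\label{thm:A}
The simple finite weight modules over a filtered algebra or a vertex algebra are exactly the modules $L_\gamma(N)$, where $\gamma\in\ft_\Q$ and $N$ is a cuspidal $A_\gamma$-module.
\end{theorem}

For a vertex algebra, $L_0+\gamma$ is bounded below on $L_\gamma(N)$. Hence every simple finite weight module is a spectral flow, in the sense of \cite{Li1}, of a positive energy twisted module. It remains to describe the cuspidal modules.

\begin{definition}
Let $P$ be a prime ideal of a filtered algebra $A$. Let $X_P$ be the group generated by the weights of $A/P$, and let $r_P$ be its rank. We call $P$ \emph{cuspidal} if $\GK A/P=2r_P$ and each element of $X_P$ has a positive multiple which is the weight of a non-zero-divisor of $A/P$.
\end{definition}

Let $\mathcal D_r$ be the algebra of differential operators on $(\C^\times)^r$. For $t\in\C^r/\Z^r$, let $K_t=\bigoplus_{k\in t}\C z^k$ be the $\mathcal D_r$-module of the corresponding rank one local system.

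\begin{theorem}\label{thm:B}
The annihilators of cuspidal modules over a filtered algebra $A$ are exactly the cuspidal ideals. Let $M$ be cuspidal of rank $r$, with annihilator $P$. There are a finite-dimensional space $E$ and an embedding $A/P\hookrightarrow\mathcal D_r\otimes\End E$ such that the modules $M[t]=K_t\otimes E$ have the following properties.
\begin{enumerate}
\item $M[0]\cong M$. In particular, the weight multiplicities of $M$ are bounded.
\item The set $\Sigma$ of those $t$ for which $M[t]$ is not simple is a finite union of translates of subtori of codimension one.
\item The modules $M[t]$ with $t\notin\Sigma$ are exactly the cuspidal modules with annihilator $P$. Two of them are isomorphic if and only if their parameters differ by an element of a fixed finite group.
\end{enumerate}
\end{theorem}

We say that $A$ has \emph{finitely many leaves} if, for some $d\geq1$, we have $[F_iA,F_jA]\subset F_{i+j-d}A$ and $\ft\subset F_dA$, and the Poisson scheme $\Spec\gr A$ has finitely many symplectic leaves. A vertex algebra is \emph{quasi-lisse} \cite{AK} if $\Spec(V/V_{(-2)}V)$ has finitely many symplectic leaves. Admissible affine vertex algebras and their Drinfeld--Sokolov reductions are quasi-lisse \cite{Ar}.

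\begin{theorem}\label{thm:C}
Consider a filtered algebra with finitely many leaves, or a quasi-lisse vertex algebra.
\begin{enumerate}
\item Each $A_\gamma$ has finitely many cuspidal ideals. They are the annihilators of those highest weight $A_\gamma$-modules $L$ whose multiplicities are bounded and whose weights are Zariski dense in a translate of $X_L\otimes\C$.
\item Every finite weight module has finite length.
\end{enumerate}
\end{theorem}

In the vertex algebra case, spectral flow by $\Hom(X,\Z)$ permutes the facets with finitely many orbits. So the simple finite weight modules of a quasi-lisse vertex algebra form finitely many families up to spectral flow.

As in \cite{BM}, one simple module may arise from several facets. Our theorems reduce the classification to primitive ideals or to highest weight modules. We do not list those for particular simple quotients, and we make no claim about modules with infinite-dimensional weight spaces.

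\subsection{Connection to earlier work}

For enveloping algebras of reductive Lie algebras, Theorems \ref{thm:A} and \ref{thm:B} go back to \cite{Fe,Ma}, and \cite{DMP} extends parabolic induction to finite-dimensional Lie superalgebras. Algebras of torus invariant differential operators are treated in \cite{MV}. For affine vertex algebras, the reduction to positive energy modules is due to Futorny and Tsylke \cite{FT}, and the reduction to highest weight modules to Kawasetsu and Ridout \cite{KR}. The closest results for $\W$-algebras concern the Bershadsky--Polyakov algebras \cite{FKR,AKR}. Finite length was proved for $\mathfrak{sl}_2$ at admissible level in \cite{ACK}; see \cite{CKLSS} for expectations in higher rank. Theorem \ref{thm:C} extends the theorem of \cite{AK} that a quasi-lisse vertex algebra has finitely many simple ordinary modules.

Besides the idea taken from \cite{BM}, we use several known devices. The algebras $A_\gamma$ appear in \cite{BGK,BLPW} and \cite{Zhu,DSK}, and the filtration of a vertex algebra by conformal weights of generators is Li's \cite{Li2}. Proposition \ref{prop:bounded} is modelled on Vogan's theorem on the components of an associated variety \cite{Vo}. The construction of $M[t]$ is a form of Mathieu's twisted localization, and \cite[\S8]{BM} realizes coherent families for $\mathfrak{sl}_{n+1}$ using local systems on a torus. Lemma \ref{lem:det} is a variant of the Ore--Sato theorem \cite{Sa}.

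\subsection{Overview of the paper}

Section \ref{sec:category} introduces the facets and the algebras $A_\gamma$, and proves Theorem \ref{thm:A} for filtered algebras. Section \ref{sec:vertex} uses the null cone to prove it for vertex algebras. In Section \ref{sec:support} we show that the associated variety of a cuspidal module has toric components in every direction. From these components we construct coherent families in Section \ref{sec:families}, proving Theorem \ref{thm:B}. Theorem \ref{thm:C} is proved in Section \ref{sec:leaves}. In Section \ref{sec:examples} we give a criterion, in terms of nilpotent orbits, for a finite $\W$-algebra to have cuspidal modules of full rank.

\section{Finite weight modules and facets}\label{sec:category}

\subsection{Preliminaries}

Fix a Euclidean inner product on $X_\R$.

For a filtered algebra, the \emph{generators} are finitely many weight vectors $a_i$, of weights $\chi_i$, whose symbols have positive degree and generate $\gr A$.

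For a vertex algebra, choose finitely many strong generators $u^i$ of weights $\chi_i$ and conformal weights $\Delta_i>0$. For $n\in\Delta_i+\Z$, let $u^i[n]$ be the mode of $u^i$ which raises $L_0$ by $n$. These modes are the \emph{generators}. We say that $u^i[n]$ has weight $\chi_i$, \emph{energy} $n$ and degree $\Delta_i$.

In both cases, a \emph{word} is a product of generators. Given a vector $v$ of a module, let $F_p$ be the span of the words of degree at most $p$ applied to $v$.

\begin{lemma}\label{lem:pbw}
The union of the $F_p$ is the submodule generated by $v$, and the generators act on its associated graded by commuting operators. Thus, for any total order on the generators, a word applied to $v$ is a combination of ordered words applied to $v$, of the same weight and energy and of no greater degree.
\end{lemma}

\begin{proof}
For filtered algebras this is clear. A vector of $V$ of conformal weight $\Delta$ is a combination of normally ordered products of derivatives of the $u^i$. On a given vector, each of its modes therefore acts as a finite sum of words of degree at most $\Delta$, and so maps $F_p$ to $F_{p+\Delta}$. The commutator of $u^i[m]$ and $u^j[n]$ is a combination of modes of the vectors $u^i_{(l)}u^j$ with $l\geq0$. These have conformal weight at most $\Delta_i+\Delta_j-1$. The last assertion follows by induction on the degree.
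\end{proof}

On a simple finite weight module, $\ft$ and $L_0$ act semisimply, since their nilpotent parts are module endomorphisms. We also use the following standard facts about a simple weight module $L$ over $A$. A nonzero weight space $L_\lambda$ is a simple $A_0$-module which determines $L$. If $L_\lambda$ is an $A_0$-subquotient of $M_\lambda$ for a weight module $M$, then $L$ is a subquotient of $M$.

\subsection{Restriction and induction}

For $\gamma\in\ft_\R$, the \emph{level} of $a_i$ is $\gamma(\chi_i)$, and the level of $u^i[n]$ is $n+\gamma(\chi_i)$. Levels of words are defined additively. Two points of $\ft_\R$ lie in the same \emph{facet} if they give the level of each generator the same sign. The facets come from a finite arrangement of hyperplanes for a filtered algebra, and from a locally finite periodic arrangement for a vertex algebra. Every facet contains a rational point.

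\begin{definition}
For a module $M$, let $\Omega_\gamma(M)$ be the space of vectors killed by all generators of negative level.
\end{definition}

By Lemma \ref{lem:pbw}, every word of negative level kills $\Omega_\gamma(M)$. Hence the words of level zero preserve it.

\begin{proposition}\label{prop:induction}
Let $\gamma\in\ft_\Q$. There is a filtered algebra $A_\gamma$, possibly zero, which acts on every $\Omega_\gamma(M)$ and whose generators are the generators of level zero. The functor $\Omega_\gamma$ gives a bijection from the simple finite weight modules with $\Omega_\gamma\neq0$ to the simple finite weight modules over $A_\gamma$. We denote its inverse by $L_\gamma$.
\end{proposition}

\begin{proof}
There is a universal module $\mathsf V$ generated by a vector $v_\gamma\in\Omega_\gamma(\mathsf V)$. For a filtered algebra it is a quotient of $A$. For a vertex algebra, take the product of all cyclic pairs $(M,v)$ with $v\in\Omega_\gamma(M)$, and let the modes of $V$ act on the diagonal vector. Products of modes of negative total level kill this vector. So the subspace it generates satisfies the truncation condition and is a $V$-module.

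The operators in $\ft$ and $L_0$ preserve $\Omega_\gamma$. By universality, the relations among words applied to $v_\gamma$ are therefore stable under commutators with these operators. Thus $\mathsf V$ is graded by weight and by level. Its levels are nonnegative, and its part of level zero lies in $\Omega_\gamma(\mathsf V)$. Universality identifies that part with the algebra of endomorphisms of $\mathsf V$ preserving the level. Let $A_\gamma$ be the opposite algebra. By Lemma \ref{lem:pbw}, the filtration $F$ makes it a filtered algebra with the stated generators, after clearing denominators in the degrees.

Let $M$ be a simple finite weight module, and let $0\neq v\in\Omega_\gamma(M)$ be a weight vector. By Lemma \ref{lem:pbw}, $v$ lies in the lowest eigenspace of $\gamma$, respectively $L_0+\gamma$, and this eigenspace is $A_\gamma v$. Hence $N=\Omega_\gamma(M)$ is that eigenspace and is simple, and $M$ is a quotient of $\mathsf V\otimes_{A_\gamma}N$.

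Conversely, let $N$ be any simple finite weight module over $A_\gamma$. The central element $\gamma$, respectively $L_0+\gamma$, acts on $N$ by a scalar. So all submodules of $\mathsf V\otimes_{A_\gamma}N$ are graded by level, and there is a unique simple quotient, with lowest level $N$. Each level is spanned by finitely many ordered words in generators of positive level applied to $N$. The weight spaces are therefore finite-dimensional.
\end{proof}

\subsection{Reduction to cuspidal modules}

\begin{proposition}\label{prop:ball}
Let $M$ be a simple finite weight module with $\Omega_\gamma(M)\neq0$ for some $\gamma\in\ft_\Q$. Then $\gamma$ can be chosen so that $\Omega_\gamma(M)$ is cuspidal.
\end{proposition}

\begin{proof}
Choose $\gamma$ so that $N=\Omega_\gamma(M)$ is nonzero of the smallest possible rank, and suppose that $N$ is not cuspidal. The generators of level zero which act nontrivially on $N$ have weights generating $X_N$. Call these weights \emph{active}.

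In the real affine span of the weights of $N$ there are points $p_j$ whose distance $R_j$ from the set of weights tends to infinity. Let $\mu_j$ be a weight nearest to $p_j$. After passing to a subsequence, the unit vectors $\xi_j=(\mu_j-p_j)/R_j$ converge to some $\xi$. If $\chi$ is active and $(\xi,\chi)<0$, then for large $j$
\[
|\mu_j+\chi-p_j|^2-R_j^2=2R_j(\xi_j,\chi)+|\chi|^2<0,
\]
so $\mu_j+\chi$ is not a weight of $N$.

Choose $\gamma'\in\ft_\Q$ with the same signs as $\xi$ on the active weights. It is nonzero on $X_N$. For large $j$, the space $N_{\mu_j}$ is killed by all generators of level zero on whose weight $\gamma'$ is negative. Hence it lies in $N'=\Omega_{\gamma+\epsilon\gamma'}(M)$ for small rational $\epsilon>0$. For such $\epsilon$, the module $N'$ is generated from $N_{\mu_j}$ by generators of $\gamma$-level zero whose weights lie in $\ker\gamma'$. Thus $X_{N'}\subset X_N\cap\ker\gamma'$, contradicting minimality.
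\end{proof}

For a filtered algebra we have $\Omega_0(M)=M$, so Theorem \ref{thm:A} follows in this case.

\section{Singular support for vertex algebras}\label{sec:vertex}

For a vertex algebra it remains to find one $\gamma$ with $\Omega_\gamma\neq0$. In this section, $M$ is a finite weight module generated by a generalized weight vector $v$. We measure weights and energies relative to those of $v$.

By Lemma \ref{lem:pbw}, $R=\gr M$ is a quotient of the polynomial ring in the variables $u^i[n]$. There is an $n_0>0$ such that $u^i[n]=0$ in $R$ for $n<-n_0$. The components of $R$ of given weight and energy have the same dimensions as those of $M$.

\subsection{The null cone}

The first step below says that $\Spec R$ lies in a null cone, as in \cite[\S2.3]{BM}. The Virasoro action then sharpens this condition.

\begin{proposition}\label{prop:nullcone}
A nonconstant monomial of weight $0\in X$ which is not nilpotent in $R$ has positive energy.
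\end{proposition}

\begin{proof}
Let $w$ be such a monomial. Its energy is not zero. Otherwise its powers, which have distinct degrees, would be linearly independent in a single finite-dimensional component of $R$.

Suppose that its energy is negative. For large $p$ we have $L_pv=0$. Modulo modes of vectors of smaller conformal weight,
\[
[L_p,u^i[n+p]]=(\Delta_ip+n)\,u^i[n].
\]
So $L_p$ preserves $F$ and induces a derivation of $R$ given by this formula. Choose a minimal prime $\mathfrak p$ not containing $w$. Minimal primes of a commutative $\Q$-algebra are stable under derivations. Therefore, if $u^i[n]$ divides $w$, then $u^i[n+p]\notin\mathfrak p$ for large $p$.

Replacing this one factor of $w$ gives a monomial $w'\notin\mathfrak p$ of weight zero and positive energy. A suitable product of powers of $w$ and $w'$ has weight and energy zero and is not nilpotent. We have already excluded this.
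\end{proof}

\begin{proposition}\label{prop:linear}
There are constants $c_1,c_2$ such that $e\geq-c_1|\lambda|-c_2$ whenever $M$ has a nonzero vector of weight $\lambda$ and energy $e$.
\end{proposition}

\begin{proof}
For each set $I$ of indices, one of two things happens. Either the $\chi_i$ with $i\in I$ satisfy a nontrivial relation with nonnegative integer coefficients, or some linear function is at least $1$ on all of them. This is the alternative which splits the null cone into chambers. Fix a relation or a function for each $I$, and let $b$ bound the coefficients of these relations.

Let $w$ be a monomial of weight $\lambda$ and energy $e$ which is not nilpotent. Write $w=w_0w_1$, where $w_0$ is a maximal factor of weight zero. Let $q_i$ be the number of modes of $u^i$ in $w_1$. By maximality, the set $I=\{i:q_i\geq b\}$ carries no relation. Applying its linear function to $\lambda=\sum q_i\chi_i$ gives $\sum q_i\leq C(|\lambda|+1)$, with $C$ independent of $w$. By Proposition \ref{prop:nullcone}, $w_0$ has nonnegative energy. So with $c_1=n_0C$ we have
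\[
e+c_1|\lambda|\geq-c_1.
\]

Now choose $K\geq c_1\max_i|\chi_i|$, and consider the finitely many variables with $-n_0\leq n<K$. Choose $b'$ such that every nilpotent squarefree monomial in these variables has vanishing $b'$-th power. In a nonzero monomial in these variables, the product of the variables with exponent at least $b'$ is not nilpotent. The monomial is thus a non-nilpotent monomial times one of bounded length. So $e+c_1|\lambda|$ is bounded below on all such monomials. Finally, multiplying by a variable with $n\geq K$ does not decrease $e+c_1|\lambda|$.
\end{proof}

\subsection{Spectral flow}

\begin{theorem}\label{thm:flow}
Every simple subquotient $L$ of $M$ has $\Omega_\gamma(L)\neq0$ for some $\gamma\in\ft_\Q$ whose facet meets the closed ball of radius $2c_1$ about $0$.
\end{theorem}

\begin{proof}
Let $0<\epsilon\leq1$. By Proposition \ref{prop:linear}, the function $e+\epsilon|\lambda|^2$ attains a minimum on the weights of $L$, say at $(\lambda_\epsilon,e_\epsilon)$. Comparing with one fixed weight of $L$ gives $\epsilon|\lambda_\epsilon|^2\leq c_1|\lambda_\epsilon|+c_3$, with $c_3$ independent of $\epsilon$. So along some sequence $\epsilon\to0$, the linear functions $\gamma_\epsilon=2\epsilon(\lambda_\epsilon,-)$ converge to a limit $\gamma_0$ with $|\gamma_0|\leq2c_1$.

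Applying $u^i[n]$ at the minimum changes our function by
\[
n+\gamma_\epsilon(\chi_i)+\epsilon|\chi_i|^2.
\]
The negative numbers among the $n+\gamma_0(\chi_i)$ are bounded away from zero. Hence, for small $\epsilon$ in our sequence, every generator of negative $\gamma_0$-level kills the weight space at $(\lambda_\epsilon,e_\epsilon)$. Take $\gamma$ to be a rational point of the facet of $\gamma_0$.
\end{proof}

Together with Propositions \ref{prop:induction} and \ref{prop:ball}, this completes the proof of Theorem \ref{thm:A}.

\section{Singular support of cuspidal modules}\label{sec:support}

\subsection{Preliminaries}

Let $M$ be a simple finite weight module of rank $r$ over a filtered algebra $A$. We replace $A$ by $A/\Ann M$ and $X$ by $X_M$. We also replace $\ft$ by a complement of $X_M^\perp$, which acts by scalars. Thus $M$ is faithful and $\dim\ft=r$. The case $r=0$ is that of a matrix algebra, so we assume $r\geq1$.

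Choose a good filtration of $M$ by graded subspaces. Then $\gr M$ is bigraded by weight and degree, and its support is the associated variety $\AV(M)\subset\Spec\gr A$. All subvarieties below are defined by bihomogeneous ideals. For an irreducible $Z\subset\AV(M)$, let $C_Z\subset X_\R$ be the rational polyhedral cone generated by the weights of $\C[Z]$.

\begin{lemma}\label{lem:cones}
We have $\C[Z]^T=\C$ for every irreducible $Z\subset\AV(M)$. The weights of $M$ lie in finitely many translates of the cones $C_Z$, where $Z$ runs over the irreducible components.
\end{lemma}

\begin{proof}
If $Z$ is a component, then its ideal is an associated prime, so a shift of $\C[Z]$ embeds in $\gr M$. The domain $\C[Z]^T$ is thus finite-dimensional and equals $\C$. The same follows for subvarieties of $Z$. For the second claim, $\gr M$ has a finite filtration whose quotients are shifts of $\C[Z']$ for irreducible $Z'\subset\AV(M)$.
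\end{proof}

So $\AV(M)$ lies in the null cone of $T$. Simplicity of $M$ ties its components together through the next lemma.

\begin{lemma}\label{lem:micro}
Let $Q$ be a graded $A$-module with a good filtration $F$. Let $U\subset\Spec\gr A$ be the complement of the zero set of a bihomogeneous ideal $I$. There is a $\Z$-filtration $G\supset F$ of $Q$ by graded subspaces, compatible with the filtration of $A$, such that $\gr^FQ\to\gr^GQ$ is an isomorphism over $U$ and
\[
\gr^GQ\hookrightarrow\Gamma(U,\gr^FQ).
\]
If $Q$ is simple and $U$ meets $\AV(Q)$, then $\bigcap_iG_iQ=0$.
\end{lemma}

\begin{proof}
Let $\tilde A\subset A[\hbar]$ and $\tilde Q\subset Q[\hbar^{\pm1}]$ be the Rees algebra and Rees module. Let $\tilde I\subset\tilde A$ be the preimage of $I$. Define $G$ by
\[
\tilde Q'=\bigoplus_iG_iQ\,\hbar^i=\{m\in Q[\hbar^{\pm1}]:\tilde I^nm\subset\tilde Q\text{ for some }n\}.
\]
Since $\tilde I$ is finitely generated as a left ideal, $\tilde Im\subset\tilde Q'$ implies $m\in\tilde Q'$. Applying this to $\hbar^{-1}m$ shows that $\gr^GQ=\tilde Q'/\hbar\tilde Q'$ has no $I$-torsion. By construction, every element of the kernel or cokernel of $\gr^FQ\to\gr^GQ$ is killed by a power of $I$. This proves the first assertion. The intersection $\bigcap_iG_iQ$ is a submodule, and it is proper as soon as $\gr^GQ\neq0$.
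\end{proof}

\subsection{Opposite directions}

We use the following remark twice. If $f$ and $g$ are linearly independent elements of a commutative domain over $\C$, then the $q+1$ products $f^ig^{q-i}$ are linearly independent.

\begin{proposition}\label{prop:bounded}
Suppose that $0\neq\theta\in X$ lies in $C_Z$ for some component $Z$ of $\AV(M)$. Then for every $\mu$, the dimensions of the spaces $M_{\mu-n\theta}$ with $n\geq0$ are bounded.
\end{proposition}

\begin{proof}
Let $U$ be the $\theta$-semistable locus, where some function of weight $n\theta$ with $n>0$ is nonzero. It meets $Z$. By Lemma \ref{lem:micro},
\[
\dim M_\nu\leq\dim\Gamma(U,\gr M)_\nu\qquad\text{for all }\nu.
\]
Filter $\gr M$ as in Lemma \ref{lem:cones}. It then suffices to bound $\dim B_{\chi-n\theta}$, for fixed $\chi\in X$, where $B=\Gamma(U\cap Z',\mathcal O)$ and $Z'\subset\AV(M)$ is irreducible and meets $U$.

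Since $\C[Z']^T=\C$, the GIT quotient of $U\cap Z'$ by $T$ is projective. Each weight space of $B$ is the space of sections of a coherent sheaf on this quotient, and so is finite-dimensional.

Suppose that all $\C[Z']_{m\theta}$ with $m>0$ have dimension at most one. Then $U\cap Z'$ is the nonvanishing locus of one function of weight $m\theta$. This function is a unit of $B$, so $\dim B_{\chi-n\theta}$ is periodic in $n$.

Otherwise some $\C[Z']_{m\theta}$ contains independent functions $f,g$. Write $n=qm+n'$ with $0\leq n'<m$. If $0\neq b\in B_{\chi-n\theta}$, then the $q+1$ elements $bf^ig^{q-i}$ are independent in $B_{\chi-n'\theta}$. This bounds $q$, so $B_{\chi-n\theta}=0$ for large $n$.
\end{proof}

\begin{definition}
A component $Z$ of $\AV(M)$ is \emph{toric} if $C_Z$ has nonempty interior and the weight spaces of $\C[Z]$ have dimension at most one. A weight vector $y\in A$ is \emph{attached} to such a component if its symbol does not vanish identically on it.
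\end{definition}

\begin{corollary}\label{cor:cover}
If $M$ is cuspidal, then the cones of the toric components cover $X_\R$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:cones}, the cones of the components cover $X_\R$. Hence so do those with nonempty interior. Let $C_Z$ be one of these, and let $\theta\in X$ be a nonzero interior point. Suppose that $\C[Z]_\chi$ contains independent functions $f,g$. There is a nonzero function $w$ of weight $n\theta-n'\chi$ for some $n,n'>0$. Then $wf^{n'}$ and $wf^{n'-1}g$ are independent of weight $n\theta$, so $\dim\C[Z]_{qn\theta}>q$ for all $q$. A shift of $\C[Z]$ embeds in $\gr M$, so this contradicts Proposition \ref{prop:bounded} applied to $-\theta$.
\end{proof}

\subsection{Localization at a toric component}

Here $M$ need not be cuspidal.

\begin{proposition}\label{prop:local}
Let $Z$ be a toric component. Every element attached to $Z$ is injective on $M$ and locally ad-nilpotent on $A$. There is a weight module $\hat M\supset M$, with bounded multiplicities, on which all these elements are bijective. Let $B\subset\End\hat M$ be generated by $A$ and their inverses. Then for $y,y'$ attached to $Z$:
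\begin{enumerate}
\item conjugation by $y$ is locally unipotent on $B$;
\item the operator $(y'y)^{-1}yy'$ is unipotent.
\end{enumerate}
If $M$ is cuspidal, then $\hat M=M$.
\end{proposition}

\begin{proof}
The weight spaces of the domain $\C[Z]$ have dimension at most one. So the degree of a weight vector of $\C[Z]$ is a linear function $\ell$ of its weight. Extend $\ell$ to an affine function on the coset containing the weights of $M$.

Choose a bihomogeneous $f\in\gr A$ which is nonzero on $Z$, vanishes on the other components, and is divisible by the symbols of all generators attached to $Z$. Every nonzero weight vector of $\C[Z]_f$ is then a unit, and $(\gr M)_f$ has a finite filtration by shifts of $\C[Z]_f$. Hence the symbols of attached elements act bijectively on $(\gr M)_f$. Moreover there is a constant $c$ such that the part of weight $\mu$ of $(\gr M)_f$ has dimension at most $c$, and lies in degrees within $c$ of $\ell(\mu)$.

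Apply Lemma \ref{lem:micro} to $U=\{f\neq0\}$. We get a separated filtration $G$ with $\gr^GM\subset(\gr M)_f$. Thus $M$ has bounded multiplicities, and attached elements are injective on it. Since $M$ is faithful, the bound on degrees gives
\begin{equation}\label{eq:vanish}
F_iA_\chi=0\qquad\text{for }i<\ell(\chi)-2c.
\end{equation}
For attached $y$, each application of $\operatorname{ad}y$ lowers $i-\ell(\chi)$ by at least one. So $\operatorname{ad}y$ is locally nilpotent.

Let $y_0$ be a weight vector with symbol $f$. Its powers form an Ore set, and we put
\[
\hat M=\bigcup_ny_0^{-n}M,\qquad G_i\hat M=\bigcup_ny_0^{-n}G_{i+n\deg y_0}M.
\]
This filtration is compatible with that of $A$, as one sees by iterating the identity $ay_0^{-1}=y_0^{-1}a+y_0^{-1}[y_0,a]y_0^{-1}$. Each weight space of $\hat M$ is $y_0^{-n}$ times a weight space of $M$, and $\gr^G\hat M=(\gr M)_f$. So an attached element $y$ is bijective on $\hat M$, and $y^{-1}$ lowers $G$ by $\deg y$.

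Filter $B$ by giving $y^{-1}$ the degree $-\deg y$. Commutators in $B$ still lower the degree by one, and \eqref{eq:vanish} holds for $B$ for the same reason as before. The map $b\mapsto y^{-1}by-b=y^{-1}[b,y]$ preserves weights and lowers degrees, which proves (1). The operator in (2) lies in $1+F_{-1}B_0$, which proves (2).

Finally, let $M$ be cuspidal. By Corollary \ref{cor:cover}, there is an element $y_1$, attached to some toric component, such that $y_0^ny_1$ has weight zero for some $n>0$. This product is injective on $M$, hence bijective. So $y_0$ is surjective on $M$, and $\hat M=M$.
\end{proof}

In particular, the multiplicities of a cuspidal module are periodic under a sublattice of finite index.

\section{Coherent families}\label{sec:families}

\subsection{Construction of the families}

We keep the conventions of Section \ref{sec:support}, and assume that $\AV(M)$ has a toric component. Choose $x_1,\dots,x_r$ attached to it, with linearly independent weights. Use these weights to identify $\ft^*$ with $\C^r$, so that $\Z^r$ has finite index in $X$. For $k\in\Z^r$ write $x^k=x_1^{k_1}\cdots x_r^{k_r}$.

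Let $\Xi$ be a set of representatives for the weights of $\hat M$ modulo $\Z^r$. Put $E_\mu=\hat M_\mu$ and $E=\bigoplus_{\mu\in\Xi}E_\mu$. Then $z^k\otimes v\mapsto x^kv$ identifies $K_0\otimes E$ with $\hat M$.

\begin{proposition}\label{prop:kummer}
The algebra $A$ acts on $K_0\otimes E$ through an embedding into $\mathcal D_r\otimes\End E$. Moreover $\GK A=2r$.
\end{proposition}

\begin{proof}
Let $a\in A_\chi$ and $\mu\in\Xi$. Either $a$ kills every $x^kE_\mu$, or $\mu+\chi=\mu'+l$ with $\mu'\in\Xi$ and $l\in\Z^r$. In the second case, put $\sigma_i(b)=x_i^{-1}bx_i$. Then
\[
(x^{k+l})^{-1}ax^k=x_r^{-l_r}\sigma_r^{k_r}\bigl(\cdots x_2^{-l_2}\sigma_2^{k_2}\bigl(x_1^{-l_1}\sigma_1^{k_1}(a)\bigr)\cdots\bigr).
\]
This is polynomial in $k$ by Proposition \ref{prop:local}(1). Its restriction to $E_\mu$ is a polynomial $p_{a,\mu}(k)$ with values in $\Hom(E_\mu,E_{\mu'})$. Thus $a$ acts on $K_0\otimes E_\mu$ by the differential operator $z^lp_{a,\mu}(z_1\partial_1,\dots,z_r\partial_r)$.

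Both algebras act faithfully on $K_0\otimes E$, so we obtain an embedding, and $\GK A\leq2r$. The elements $x^kg$, with $k\in\Z_{\geq0}^r$ and $g$ a monomial in a basis of $\ft$, are linearly independent. This gives the opposite inequality.
\end{proof}

For the rest of this section $M$ is cuspidal, so $M=\hat M$. We put $M[t]=K_t\otimes E$. Its weight spaces are the spaces $z^kE_\mu$, of weight $\mu+k$, for $k\in t$ and $\mu\in\Xi$. Each $M[t]$ is faithful, and Theorem \ref{thm:B}(1) holds.

\subsection{The singular parameters}

Let $\mathcal Y$ be the set of elements which are attached to some toric component and whose weight lies in $\Z^r$. By Corollary \ref{cor:cover}, every element of $X$ has a positive multiple which is the weight of an element of $\mathcal Y$. For $y\in\mathcal Y$ of weight $l$, put
\[
\delta_y(k)=\det(y:z^kE\to z^{k+l}E).
\]
This polynomial has no zeros on $\Z^r$.

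\begin{lemma}\label{lem:det}
Up to a scalar, each irreducible factor of $\delta_y$ has the form $\gamma(k)-c$, where $c\in\C$, $\gamma\in\ft_\Q$ and $\gamma(l)\neq0$.
\end{lemma}

\begin{proof}
Let $y'\in\mathcal Y$, of weight $l'$, be attached to the same component as $y$. Proposition \ref{prop:local}(2) gives
\[
\delta_y(k+l')\,\delta_{y'}(k)=\delta_{y'}(k+l)\,\delta_y(k)
\]
on $\Z^r$, and hence identically. Let $H$ be an irreducible component of the zero set of $\delta_y$, and let $\Lambda\subset\Z^r$ be its stabilizer under translation. Consider the parts of the divisors of $\delta_y$ and $\delta_{y'}$ supported on translates of $H$. They are elements $D,D'$ of the group ring $\Z[\Z^r/\Lambda]$, and they satisfy $(e^{l'}-1)D=(e^l-1)D'$. Applying the linear map $e^\nu\mapsto\nu$ gives
\[
\deg(D)\,l'=\deg(D')\,l\qquad\text{in }(\Z^r/\Lambda)\otimes\Q,
\]
where $\deg$ is the sum of the coefficients. Now $\deg D>0$, and the possible $l'$ span $\Q^r$. So $l$ spans $(\Z^r/\Lambda)\otimes\Q$. Since the hypersurface $H$ is stable under $\Lambda\otimes\C$, it is a translate of that space, and $l\notin\Lambda\otimes\C$.
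\end{proof}

Call two points of $\C^r$ \emph{adjacent} if they are equal or differ, up to sign, by a standard basis vector. Say that a weight $\lambda$ of $M[t]$ is \emph{linked} to $\lambda'$ if $A_{\lambda-\lambda'}A_{\lambda'-\lambda}$ acts nontrivially on $M[t]_\lambda$. Call $k\in\C^r$ \emph{good} if two conditions hold: every $z^kE_\mu$ is a simple $A_0$-module, and $\mu+k$ is linked to $\mu'+k'$ for all $\mu,\mu'\in\Xi$ and all $k'$ adjacent to $k$.

The good points form a Zariski open set. It contains every coset $t$ with $M[t]$ simple, so it is nonempty. The definition has the following immediate consequence.

\begin{itemize}
\item[$(*)$] Let $Y\subset t$ be a set of good points which is connected under adjacency. If a simple subquotient of $M[t]$ has a weight in $\Xi+Y$, then it has the same multiplicities as $M[t]$ on all of $\Xi+Y$.
\end{itemize}

\begin{lemma}\label{lem:simple}
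If $M[t]$ has a cuspidal subquotient $L$ of rank $r$, then $M[t]=L$.
\end{lemma}

\begin{proof}
The weights of $L$ are Zariski dense. So $L$ has weights $\mu+k$ with $k$ at the center of arbitrarily large boxes of good points of $t$. By $(*)$, the multiplicities of $L$ and $M[t]$ agree on these boxes. Both are periodic, so they agree everywhere.
\end{proof}

\begin{proposition}\label{prop:sigma}
For each $y\in\mathcal Y$, the zeros of $\delta_y$ map into $\Sigma$. If the weights of $y_1,\dots,y_p\in\mathcal Y$ generate $X_\R$ as a cone, then $\Sigma$ is the image of the zero set of $\delta_{y_1}\cdots\delta_{y_p}$.
\end{proposition}

\begin{proof}
Suppose that $\delta_y(k)=0$ with $k\in t$. Since $y$ is locally ad-nilpotent, the vectors killed by a power of $y$ form a submodule of $M[t]$, which is nonzero. It is proper, because Lemma \ref{lem:det} gives $\delta_y(k+nl)\neq0$ for all large $n$.

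Now suppose that no $\delta_{y_j}$ vanishes on $t$. Then the $y_j$ are bijective on $M[t]$. Each $y_j$ is the first factor of some product of these elements of weight zero. So the $y_j$ are bijective on every submodule, and hence on every subquotient. Any simple subquotient is therefore cuspidal of rank $r$, and Lemma \ref{lem:simple} applies.
\end{proof}

With Lemma \ref{lem:det}, this proves Theorem \ref{thm:B}(2).

\begin{proof}[Proof of Theorem \ref{thm:B}(3)]
Put $S=\C[\ft^*]$, and let $\mathfrak m_\lambda\subset S$ be the maximal ideal of $\lambda$. The formula
\begin{equation}\label{eq:rho}
\rho_\lambda(a)=\bigoplus_{\mu\in\Xi}p_{a,\mu}(\lambda-\mu)
\end{equation}
defines an injective map of $S$-algebras $\rho:A_0\to S\otimes\End E$. The representation $\rho_\lambda$ is the direct sum of the weight spaces $M[\lambda-\mu]_\lambda$.

If $\rho_\lambda(a)=0$, then $a^{\dim E}\in\mathfrak m_\lambda A_0$ by the Cayley--Hamilton theorem. Let $L$ be a simple finite weight module over $A$ with $L_\lambda\neq0$. The ideal $\ker\rho_\lambda$ acts on $L_\lambda$ by nilpotent operators, hence by zero. So $L_\lambda$ is a composition factor of $\rho_\lambda$, and $L$ is a subquotient of some $M[t]$. If $L$ is cuspidal and faithful, then it has rank $r$, and $L=M[t]$ by Lemma \ref{lem:simple}. Conversely, a simple $M[t]$ is plainly cuspidal and faithful.

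Two simple finite weight modules are isomorphic exactly when the traces of $A_0$ on all their weight spaces agree. For $M[t]$ and $M[t+\nu]$, this forces $\nu\in X/\Z^r$. For such $\nu$, it amounts to identities between the polynomials $\operatorname{tr}p_{a,\mu}(\lambda-\mu)$ on Zariski dense sets of $\lambda$. The condition is thus independent of $t$, and it defines a subgroup of the finite group $X/\Z^r$.
\end{proof}

\subsection{Cuspidal ideals}

The next proposition completes the proof of Theorem \ref{thm:B}.

\begin{proposition}\label{prop:ideals}
An ideal $P$ of a filtered algebra is the annihilator of a cuspidal module if and only if it is cuspidal.
\end{proposition}

\begin{proof}
If $P=\Ann M$ with $M$ simple, then $P$ is prime and $X_P=X_M$. If $M$ is cuspidal, then the elements of $\mathcal Y$ are bijective on $M$, so they are non-zero-divisors of $A/P$. With Proposition \ref{prop:kummer}, this shows that $P$ is cuspidal.

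Conversely, let $P$ be cuspidal. As before, we may assume that $P=0$ and that $X=X_P$ has rank $r$. The kernel of $S\to A$ is stable under translation by the weights of non-zero-divisors, so it is zero. The elements of $A$ killed on the left by a nonzero element of $S$ form a two-sided ideal. This ideal is finitely generated as a right ideal, so one nonzero element of $S$ kills it. As $A$ is prime, it vanishes. Thus $A$ is torsion-free over $S$.

By Hilbert's theorem applied to $\gr A$, the algebra $A_0$ is finitely generated and each $A_\chi$ is a finite $A_0$-module. Let $K$ be the fraction field of $S$. If $A_0\otimes_SK$ were infinite-dimensional, then $\GK A_0\geq r+1$. Multiplying $A_0$ by monomials in $r$ non-zero-divisors of independent weights would then give $\GK A\geq2r+1$. Hence $A_0\otimes_SK$ is finite-dimensional, and $A_0[g^{-1}]$ is free of finite rank over $S[g^{-1}]$ for some $0\neq g\in S$.

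Choose homogeneous non-zero-divisors $y_j,y_j'$ such that the finitely many weights of the $y_j$ generate $X_\R$ as a cone, and $y_j'y_j\in A_0$. These products are invertible in $A_0\otimes_SK$. After enlarging $g$, they are invertible in $A_0[g^{-1}]$.

Now choose $\lambda$ such that $g$ has no zero on $\lambda+X$. Then $A/A\mathfrak m_\lambda$ is a nonzero finite weight module. The $y_j$ are injective on any simple quotient $L$ of it, so $L$ is cuspidal of rank $r$. By Proposition \ref{prop:kummer}, $\GK A/\Ann L=2r$. Proper quotients of a prime Noetherian algebra have smaller Gelfand--Kirillov dimension, so $\Ann L=0$.
\end{proof}

\section{Algebras with finitely many leaves}\label{sec:leaves}

\subsection{Preliminaries}

We use two known results about a filtered algebra $A$ with finitely many leaves. First, $A$ has finitely many simple finite-dimensional modules \cite{ES}. Second, if $P$ is a primitive ideal, then the variety $\mathsf V(P)$ of $\gr(A/P)$ is the closure of a single leaf \cite{Gi}.

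\begin{lemma}\label{lem:fixed}
For a filtered algebra with finitely many leaves, or a quasi-lisse vertex algebra, every $A_\gamma$ has finitely many leaves.
\end{lemma}

\begin{proof}
Let a reductive group act by Poisson automorphisms on an affine scheme with finitely many leaves. Its fixed locus is Poisson, with bracket computed using invariant functions. The leaves of the fixed locus are the components of the fixed loci in the original leaves, so they are finite in number. Closed Poisson subschemes inherit this finiteness. For a filtered algebra, $\Spec\gr A_\gamma$ is a closed Poisson subscheme of the fixed locus of the subtorus generated by $\gamma$.

For a vertex algebra we use the finite order automorphism $\exp(2\pi i(L_0+\gamma))$. For a homogeneous $a\in V$, let $o(a)$ be its mode of level zero if $a$ is fixed by this automorphism, and put $o(a)=0$ otherwise. Send $a$ to the class of $o(a)$ in $\gr A_\gamma$, in the degree given by the conformal weight of $a$.

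On the associated graded of the universal module, all modes commute and those of negative level vanish. So our map sends $a_{(-1)}b$ to the product of the images of $a$ and $b$. It kills $a_{(-2)}b=(\partial a)_{(-1)}b$, because the modes of $\partial a$ are multiples of those of $a$, which have smaller degree. For fixed vectors $a$ and $b$, we have $[o(a),o(b)]=o(a_{(0)}b)$ modulo lower degree. Thus $\Spec\gr A_\gamma$ is a closed Poisson subscheme of the fixed locus in $\Spec(V/V_{(-2)}V)$.
\end{proof}

\begin{lemma}\label{lem:unit}
Let $A$ have finitely many leaves. A weight vector $y\in A$ whose symbol $\bar y$ has positive degree and is not nilpotent has no right inverse.
\end{lemma}

\begin{proof}
Choose a component of $\Spec\gr A$ on which $\bar y$ is nonzero. Its dense leaf $U$ is open in $\Spec\gr A$. Associated primes are stable under derivations \cite{Se}, so they define closures of leaves. Hence $U$ has no embedded points, and $\bar y$ is a non-zero-divisor of $\Gamma(U,\gr A)$.

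Apply Lemma \ref{lem:micro} to the left module $A$, and suppose that $yv=1$. The left ideal $\bigcap_iG_iA$ does not contain $1$, so it does not contain $v$. Thus $v$ has a nonzero symbol $\bar v\in\Gamma(U,\gr A)$. The product $\bar y\bar v$ is nonzero, so it is the symbol of $1$. Therefore $\bar y$ has no zeros on $U$.

But $\bar y$ vanishes at the vertex of the cone $\overline U$, and hence on a divisor. This is impossible, since $\overline U\setminus U$ is a union of leaves and has codimension at least two.
\end{proof}

\subsection{Highest weight modules in coherent families}

\begin{theorem}\label{thm:hw}
Let $A$ have finitely many leaves. Let $P$ be a primitive ideal, and put $r=r_P$. The following are equivalent.
\begin{enumerate}
\item The ideal $P$ is cuspidal.
\item $P$ is the annihilator of a highest weight module whose multiplicities are bounded and whose weights are Zariski dense in a translate of $X_P\otimes\C$.
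\item $\mathsf V(P)$ has dimension $2r$, and its generic $T$-orbits have dimension $r$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $P=0$ and $X=X_P$. If $r=0$, each condition says that $A$ is finite-dimensional. So let $r\geq1$.

\emph{(2) implies (3).} By Lemma \ref{lem:cones}, the associated variety of the module has a component $Z$ whose cone has nonempty interior. The weight multiplicities of the domain $\C[Z]$ are bounded, hence at most one, so $Z$ is toric. Proposition \ref{prop:kummer} gives $\dim\mathsf V(P)=2r$, and $Z\subset\mathsf V(P)$ contains an orbit of dimension $r$.

\emph{(3) implies (1).} Put $R=\C[\mathsf V(P)]$. We claim that the weights of $R$ generate $X_\R$ as a cone. Otherwise some $0\neq\gamma\in\ft_\Q$ is nonnegative on all of them. The part of $R$ where $\gamma$ is positive is then a Poisson ideal, and the quotient is the subalgebra $R'$ where $\gamma$ is zero. So $R'$ is a domain with finitely many leaves. The class of $\gamma$ in degree $d$ is Poisson central in $R'$, so it is constant, and hence zero. Then $\gamma$ acts trivially on $R$, contrary to (3).

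Thus each element of $X$ has a positive multiple which is the weight of some $y$ whose symbol is nonzero in $R$. Since $\mathsf V(P)$ is irreducible, $\GK A/Ay<\GK A$. Nonzero left ideals of the prime Noetherian algebra $A$ have full dimension, so $Ay$ is essential. By Goldie's theorem, $y$ is a non-zero-divisor.

\emph{(1) implies (2).} Take a faithful cuspidal module $M$, and use the notation of Section \ref{sec:families}. We first show that the normal vectors of the components of $\Sigma$ span $\ft$. Otherwise they all vanish on some $0\neq l\in\Z^r$. Choose $y,y'\in\mathcal Y$ of weights $nl$ and $-nl$, with $n>0$. By Lemma \ref{lem:det} and Proposition \ref{prop:sigma}, $\delta_y$ and $\delta_{y'}$ are constant. So the determinant of $\rho(yy')$, defined in \eqref{eq:rho}, is a nonzero constant. By the Cayley--Hamilton theorem $yy'$ is invertible, contradicting Lemma \ref{lem:unit}.

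We can therefore choose $t=k_0+\Z^r$ such that the normal vectors $\gamma_1,\dots,\gamma_p\in\ft_\Q$ of the components of $\Sigma$ through $t$ span $\ft$. The points which are not good form an algebraic subset of the preimage of $\Sigma$. They thus lie in finitely many of its hyperplanes. Hence there is a constant $c$ with the following two properties, where $\nu\in\Z^r$.
\begin{enumerate}
\item[(a)] The point $k_0+\nu$ is good if $|\gamma_i(\nu)|>c$ for all $i$.
\item[(b)] For each $i$ and very general $w\in\ker\gamma_i$, the point $k_0+w+\nu$ is good if $|\gamma_i(\nu)|>c$.
\end{enumerate}

In (b), the two sets $\gamma_i(\nu)>c$ and $\gamma_i(\nu)<-c$ are connected under adjacency. Suppose that a weight of $M[t+w]$ over the first set were linked to a weight over the second. By $(*)$, a single simple subquotient would then contain all weights over both sets, and so would be cuspidal of rank $r$. This contradicts Lemma \ref{lem:simple}, since $t+w\in\Sigma$. The absence of a link is a closed condition on $w$, so it also holds at $w=0$.

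Choose $l\in\Z^r$ on which no $\gamma_i$ vanishes, and change signs so that all $\gamma_i(l)>0$. The region where all $\gamma_i(\nu)>c$ contains a connected union $Y$ of boxes of growing size, centered at the large multiples of $l$. By (a) and $(*)$, some simple subquotient $L$ of $M[t]$ has full multiplicities on $\Xi+k_0+Y$. Its weights are Zariski dense and its multiplicities are bounded. It is faithful, since a polynomial $p_{a,\mu}$ vanishing on arbitrarily large boxes is zero.

Any two weights of $L$ are linked. So the absence of links proved above shows that $\gamma_i(\nu)\geq-c$ for every $i$ and every weight $\mu+k_0+\nu$ of $L$. Since the $\gamma_i$ span $\ft$, the function $\gamma=\sum\gamma_i$ attains its minimum on a finite nonempty set of weights of $L$. Thus $\Omega_\gamma(L)$ is nonzero and finite-dimensional.
\end{proof}

\subsection{Finite length}

\begin{proof}[Proof of Theorem \ref{thm:C}]
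Let $A$ be a filtered algebra with finitely many leaves. It has finitely many facets, and by Lemma \ref{lem:fixed} and \cite{ES}, each $A_\gamma$ has finitely many simple finite-dimensional modules. So $A$ has finitely many highest weight modules. By Theorem \ref{thm:hw}, it has finitely many cuspidal ideals. Lemma \ref{lem:fixed} allows us to apply this to each $A_\gamma$ in either of our two settings, which proves (1).

In the family attached to a cuspidal ideal, only finitely many members have their weights in a given coset of $X$. By Theorem \ref{thm:A}, the algebra $A$ therefore has only finitely many simple finite weight modules with weights in a given coset.

For (2), we may assume that $M$ is generated by one generalized weight vector. Then $M$ has only finitely many isomorphism classes of simple subquotients. For a filtered algebra we have just shown this. For a vertex algebra, Theorem \ref{thm:flow} shows that finitely many facets suffice, and we apply the preceding paragraph to the corresponding algebras $A_\gamma$.

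For each of these classes, choose a weight at which it is nonzero, including the energy in the vertex algebra case. Every nonzero subquotient of $M$ is nonzero at one of the chosen weights. So the length of $M$ is at most the sum of the dimensions of the corresponding weight spaces of $M$.
\end{proof}

In particular, the finite weight modules in Theorem \ref{thm:C} form the Serre subcategory generated by the modules $L_\gamma(N)$. This is the analog of the description in \cite{BM} of finite weight modules as extensions of objects from the Weyl conjugates of Category $\mathcal O$.

\section{Explicit examples}\label{sec:examples}

Let $e$ be a nilpotent element of a semisimple Lie algebra $\g$, with Slodowy slice $\mathcal S$. Let $T$ be a maximal torus in the centralizer of its $\mathfrak{sl}_2$-triple in the adjoint group, and put $r=\dim T$. The finite $\W$-algebra $U(\g,e)$ has associated graded $\C[\mathcal S]$ \cite{Pr}. Its central reductions have finitely many leaves, namely the components of the intersections of $\mathcal S$ with nilpotent orbits. Every simple finite weight module has a central character, so all three main theorems apply to it.

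\begin{corollary}\label{cor:W}
The algebra $U(\g,e)$ has a cuspidal module of rank $r$ if and only if, for some nilpotent orbit $\mathbb O$, the variety $\overline{\mathbb O}\cap\mathcal S$ has an irreducible component of dimension $2r$ on which $T$ acts with finite kernel.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:hw}, it suffices to show that every irreducible component of $\overline{\mathbb O}\cap\mathcal S$ is $\mathsf V(P)$ for some primitive $P$. By \cite[\S1.2]{Lo}, there is a primitive ideal $J\subset U(\g)$ with variety $\overline{\mathbb O}$, and an ideal $J_\dagger\subset U(\g,e)$ with variety $\overline{\mathbb O}\cap\mathcal S$. The minimal primes over $J_\dagger$ are primitive by Losev's appendix to \cite{ES}. Their varieties are irreducible by \cite{Gi} and cover $\overline{\mathbb O}\cap\mathcal S$.
\end{proof}

\begin{example}
Let $\g$ be simple and $e=0$. The criterion asks for a nilpotent orbit of dimension $2\operatorname{rk}\g$. The minimal nonzero orbit has dimension $2h^\vee-2\geq2\operatorname{rk}\g$, with equality exactly in types $A$ and $C$. This recovers the restriction found by Fernando \cite{Fe}.
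\end{example}

\begin{example}
Every finite $\W$-algebra of type $A$ has cuspidal modules of rank $r$. Indeed, let $e\in\mathfrak{sl}_n$ have Jordan type $\lambda_1\geq\dots\geq\lambda_k$ with $k\geq2$, so that $r=k-1$. Let $\mathbb O$ have type
\[
(\lambda_1+1,\lambda_2,\dots,\lambda_{k-1},\lambda_k-1).
\]
An orbit of type $\mu$ has dimension $n^2-n-2\sum_i(i-1)\mu_i$, so $\overline{\mathbb O}\cap\mathcal S$ has dimension $2r$. It is connected, and it is normal by \cite{KP}, so it is irreducible.

For $1\leq i<k$, consider the slice in the Levi subalgebra obtained by merging the blocks $i$ and $i+1$. It contains a nilpotent element in which the parts $(\lambda_i,\lambda_{i+1})$ are replaced by $(\lambda_i+1,\lambda_{i+1}-1)$. This element lies in $\overline{\mathbb O}\cap\mathcal S$ and is not block diagonal. So it has a nonzero component of $T$-weight $\pm(\epsilon_i-\epsilon_{i+1})$. These weights span $\ft^*$, and Corollary \ref{cor:W} applies.
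\end{example}

\end{document}
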